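# Multicommodity Flows Have No Small Sketches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how much must be stored about an undirected network with $k$ terminals in order to approximate its multicommodity flows. We prove that approximation within a constant factor $q$ requires $2^{k^{\Omega(1/q^3)}}$ bits, whatever the data structure, and that every factor below $2$ requires $2^{\Omega(k)}$ bits. The same bounds hold for the number of vertices of a flow sparsifier, with arbitrary Steiner vertices and capacities. Representations of quasi-polynomial size must lose a factor $\Omega((\log k/\log\log k)^{1/3})$.

The proof has parallels with the method of pliability and overcasts, introduced by Romero, Wrochna and Živný for Max-CSPs. Our main tool is a product of networks that imposes exponentially many bottlenecks on the same commodities, each of which can be switched on independently.

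## 1 Introduction

Gomory and Hu [8] showed that the maximum flows between all pairs of $k$ terminals in a network are recorded by a tree on the terminals. The situation is less clear when several pairs must be served at once. Leighton and Moitra [13] constructed a network on the terminals that preserves all multicommodity flows within a factor $O(\log k/\log\log k)$. Makarychev and Makarychev [14] proved that such a network may have to lose $\Omega(\sqrt{\log k/\log\log k})$.

A constant factor is possible with more space. Chuzhoy [4] obtained one by adding non-terminal (*Steiner*) vertices, whose number depends on the capacities. Andoni, Gupta and Krauthgamer [1] dropped the requirement that the representation be a graph. They obtained the factor $1+\varepsilon$ with a data structure of $(\varepsilon^{-1}\log k)^{O(k^2)}$ words. This leaves the following question:

> *Can the multicommodity flows of a network be stored, up to a constant factor, in space polynomial in the number of terminals?*

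We show that they cannot, even in space $2^{k^{o(1)}}$.

A *demand* $d$ assigns a non-negative number to each pair of terminals. Let $\lambda(G,d)$ be the largest $\lambda$ such that $\lambda d$ can be routed fractionally within the capacities of $G$. A *flow sparsifier of quality $q$* is a network $H$ with the same terminals such that $\lambda(G,d)\le\lambda(H,d)\le q\lambda(G,d)$ for all $d$.

We ask less of a data structure. A *sketch of quality $q$* encodes $G$ as a bit string. Given this string and a $\{0,1\}$-valued demand $d$, a fixed decoder must accept if $\lambda(G,d)\ge1$ and reject if $\lambda(G,d)<1/q$. There is no limit on running time.

**Theorem 1.1.** *There is $\kappa>0$ such that the following holds for all large $k$ and all $1\le q\le\kappa(\log k/\log\log k)^{1/3}$. In the worst case over undirected $k$-terminal networks, sketches of quality $q$ need at least $2^{k^{\kappa/q^3}}$ bits, and flow sparsifiers of quality $q$ need at least that many vertices.*

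In particular, size $2^{(\log k)^{O(1)}}$ forces quality $\Omega((\log k/\log\log k)^{1/3})$. For small $q$ we obtain a fully exponential bound.

**Theorem 1.2.** *For every fixed $1\le q<2$, sketches of quality $q$ need $2^{\Omega(k)}$ bits, and flow sparsifiers of quality $q$ need $2^{\Omega(k)}$ vertices. This holds even if only unit demands forming a matching have to be preserved.*

There are $2^{O(k\log k)}$ matchings. For these queries, a table of all the answers is therefore optimal up to a logarithmic factor in the exponent.

The bounds on sketches also hold for randomised schemes that answer each fixed query correctly with probability $2/3$. In directed networks the trade-off is stronger.

**Theorem 1.3.** *For directed networks with $r$ prescribed source–sink pairs and $1\le q\le\sqrt r/26$, sketches of quality $q$ need $2^{\Omega(r/q^2)}$ bits.*

For comparison, John's theorem approximates the routable demands on $r$ pairs within a factor $\sqrt r$ using a single ellipsoid.

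### 1.1 Comparing networks: pliability and overcasts

Romero, Wrochna and Živný [15] compare two weighted structures through their optimum values against every possible target. By Farkas' lemma, one structure dominates another exactly when a suitable random map, an *overcast*, exists. They call a class *size-pliable* if its members are close, in this comparison, to structures of bounded size. Their examples of classes that are not size-pliable use counting and high girth.

Flow sparsification is a quantitative size-pliability question in which the targets are metrics on the terminals. Our argument has parallels with their method, although their theorems concern maximisation and do not apply directly. We fix demands $d_1,\dots,d_M$ and targets $D_1,\dots,D_M$. For every $J\subseteq[M]$ we then build a network that dominates each $d_i$ with $i\notin J$, yet has a small optimum against each $D_j$ with $j\in J$.

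The network is a product with one factor for each $j\in J$. Domination is certified by a random lift into the product, and the small optimum by projection onto the $j$-th factor. The essential point is that the loss does not grow with the number of factors.

### 1.2 Related work

Exact representations were already known to be large. Krauthgamer and Rika [11] and Khan, Raghavendra, Tetali and Végh [9] proved $2^{\Omega(k)}$ lower bounds for preserving terminal cuts exactly. Krauthgamer and Mosenzon [10] showed that exact flow sparsifiers have unbounded size for six terminals. For quality $1+\varepsilon$, their construction gives $\Omega(k/\mathrm{poly}(\varepsilon))$ vertices; see [2].

Chen and Tan [2] proved that sparsifiers obtained by *contraction* have unbounded size at quality $1+10^{-18}$. Chen, Tan and Yang [3] recently gave further lower bounds for sparsifiers with Steiner vertices. We know of no earlier superpolynomial lower bound for sketches of a fixed quality $q>1$. Nor do we know of a $2^{k^{\Omega(1)}}$ bound for unrestricted sparsifiers of such quality.

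Two of our ingredients have precedents elsewhere. Grids with diagonal edges and terminals on opposite faces appear in the directed multicut gap of Saks, Samorodnitsky and Zosin [16]. Encoding information in graphs of high girth is standard for distance oracles [17].

### 1.3 Overview

Section 2 reduces the theorems to a shattering statement. Section 3 constructs the product. Sections 4, 5 and 6 apply it to prove Theorems 1.2, 1.1 and 1.3, respectively. Section 7 lists open questions.

## 2 Preliminaries

### 2.1 Networks and targets

Networks are undirected until Section 6. Parallel edges are allowed, and $T$ denotes the set of terminals. A *target* is a pseudometric $D$ on $T$. For a network $G$ with capacities $c$, put
$$\mathrm{opt}(G,D)=\min_{\bar D}\sum_{uv\in E(G)}c(uv)\bar D(u,v),$$
where $\bar D$ ranges over the pseudometrics on $V(G)$ that extend $D$. Write $\langle d,D\rangle=\sum_{\{s,t\}}d(s,t)D(s,t)$.

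**Observation 2.1.** $\lambda(G,d)\,\langle d,D\rangle\le\mathrm{opt}(G,D)$.

*Proof.* Every walk from $s$ to $t$ has $\bar D$-length at least $D(s,t)$. Sum this over a routing of $\lambda(G,d)\,d$. ∎

Conversely, linear programming duality shows that $d$ is routable if $\mathrm{opt}(G,D)\ge\langle d,D\rangle$ for all $D$. Thus random paths play the role that overcasts play in [15]. We only need the direction proved above.

### 2.2 Shattering

**Definition 2.2.** The $\{0,1\}$-valued demands $d_1,\dots,d_M$ on $T$ are *$\theta$-shattered* if for every $J\subseteq[M]$ there is a network $G_J$ with terminals $T$ such that
$$\lambda(G_J,d_i)\ge1\quad(i\notin J),\qquad \lambda(G_J,d_j)\le\theta\quad(j\in J).$$

Adding isolated terminals preserves this property.

**Lemma 2.3.** *Suppose that $M$ demands are $\theta$-shattered and that $\delta:=(1-q\theta)/2>0$.*

1. *Sketches of quality $q$ need at least $M$ bits, or $\Omega(M)$ bits if they are randomised.*
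2. *If every $G_J$ has a flow sparsifier of quality $q$ on at most $N$ vertices, then $M\le N^2\log_2(N^4/\delta+2)$.*

*Proof.* The decoder rejects $d_j$ on the sketch of $G_J$ exactly when $j\in J$. Hence the $2^M$ sketches are distinct. A randomised sketch gives a one-way protocol for retrieving a chosen bit of an $M$-bit string, which needs $\Omega(M)$ bits [12].

For the second part, let $H$ be the sparsifier of $G_J$. Merge its parallel edges and pad it to a fixed set of $N$ vertices. Obtain $H'$ by replacing each capacity $c$ with the least multiple of $\delta/N^2$ that is at least $\min(c,N^2)$.

If $i\notin J$, then $H$ routes $d_i$ along simple paths. The total demand is at most $N^2$, so $H'$ routes $d_i$ too.

Suppose that $H'$ routes $d_j$ for some $j\in J$. Discard path flow of value at most $\delta/N^2$ through each edge, so as to respect the capacities of $H$. At most $\delta$ is discarded in total. Hence $\lambda(H,d_j)\ge1-\delta>q\theta$, a contradiction.

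Thus $H'$ determines $J$, and there are at most $(N^4/\delta+2)^{N^2}$ possibilities for $H'$. ∎

### 2.3 Codes and high girth

**Lemma 2.4.** *For integers $L\ge3$ and $m\ge1$, there are at least $\exp(m/(3L))$ functions $[m]\to[L]$, any two of which agree in at most $2m/L$ places.*

*Proof.* By the Chernoff bound, at most an $\exp(-m/(3L))$ fraction of all functions agree with a given one in more than $2m/L$ places. Choose functions greedily, as in Gilbert's bound [7]. ∎

Erdős and Sachs [6] proved that for $\Delta,g\ge3$ there is a $\Delta$-regular graph of girth at least $g$ on at most $4\Delta^g$ vertices. Taking its bipartite double cover and applying König's edge-colouring theorem [5] gives the following.

**Lemma 2.5.** *For $\Delta,g\ge3$, there is a bipartite graph of girth at least $g$, on at most $8\Delta^g$ vertices, whose edge set is a disjoint union of $\Delta$ perfect matchings.*

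High girth provides functions that grow quickly along one path and slowly elsewhere.

**Lemma 2.6.** *Let $B$ have girth at least $2L^3$, and let $z=u_0u_1\dots u_\ell$ be a path in $B$ with $\ell\le L$. There is $\pi_z\colon V(B)\to[0,\ell]$ that satisfies $\pi_z(u_a)=a$ for all $a$ and changes by at most $L^{-2}$ along every edge outside $z$.*

*Proof.* Let $\mathrm{dist}$ denote distance in $B-E(z)$, and put
$$\pi_z(u)=\min\Big\{\ell,\ \min_a\big(a+L^{-2}\mathrm{dist}(u_a,u)\big)\Big\}.$$
The second property is immediate. For $a\ne b$, a path from $u_a$ to $u_b$ in $B-E(z)$ and the path $z$ together contain a cycle. Hence $\mathrm{dist}(u_a,u_b)\ge2L^3-L\ge L^3$, which gives $\pi_z(u_b)=b$. ∎

## 3 Products of skeletons

We describe all our constructions by a common set of data.

**Definition 3.1.** A *skeleton* has finite sets $T$ of terminals, $S$ of *states* and $Y$ of *routes*, together with the following.

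- Edges of two kinds. A *port* joins a terminal to a state. An *arc* is directed from a state to a state and is labelled by a route.
- For each $y\in Y$, distinct terminals $s_y,t_y$ and a random path $P_y$ from $s_y$ to $t_y$. This path consists of a port, a directed path of arcs labelled $y$, and another port.
- A *potential* $\varphi\colon S\cup T\to\mathbb R^Y$.

The *defect* of a port $tv$ is $\rho(tv)=\|\varphi(t)-\varphi(v)\|_\infty$. The defect of an arc $vv'$ labelled $y$ is
$$\rho(vv')=\|\varphi(v')-\varphi(v)-\mathbf 1_y\|_\infty,$$
where $\mathbf 1_y$ is the unit vector of coordinate $y$.

Let $f_y(e)$ be the probability that $P_y$ uses the edge $e$. Let $f_y(v)$ be the probability that it leaves the state $v$ along an arc.

Now fix non-empty sets $Y_1,\dots,Y_M\subseteq Y$, where $M\ge2$. Let $d_i$ demand one unit between $s_y$ and $t_y$ for each $y\in Y_i$. Define
$$D_i(s,t)=\max_{z\in Y_i}|\varphi_z(s)-\varphi_z(t)|,\qquad W=3M|Y|,$$
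$$c(e)=\max_i\sum_{y\in Y_i}f_y(e),\qquad \beta(v)=\max_{i\ne j}\sum_{y\in Y_i\cap Y_j}f_y(v).$$

With capacities $c$, the skeleton routes every $d_i$. To obstruct $d_j$, we make the routes of $Y_j$ share a bottleneck at each state $v$. No other demand sends more than $\beta(v)$ through this bottleneck.

**Lemma 3.2 (Product Lemma).** *For every $J\subseteq[M]$ there is a network $G_J$ with terminals $T$ that routes each $d_i$ with $i\notin J$, and that satisfies, for each $j\in J$,*
$$\mathrm{opt}(G_J,D_j)\le\sum_{\text{arcs }e}c(e)\rho(e)+\sum_{\text{ports }e}c(e)\big(\rho(e)+W\big)+3\sum_{v\in S}\beta(v).\tag{1}$$

*Proof.* Let $I=\{(j,y):j\in J,\ y\in Y_j\}$, and put
$$Q=\{0,\dots,W-1\}^I,\qquad Q^+=\{0,\dots,W\}^I.$$
Then $|Q^+|/|Q|\le\exp(|I|/W)\le\exp(1/3)<3/2$.

For $j\in J$ and $\sigma\subseteq Y_j$, let $\chi_{j,\sigma}\in\{0,1\}^I$ be the indicator vector of $\{j\}\times\sigma$. For $y\in Y$, let $\chi_y$ be the indicator vector of the pairs in $I$ with second entry $y$.

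The network $G_J$ has vertex set $T\cup(S\times Q^+)$ and three kinds of edges.

- For each port $e=tv$ and each $w\in Q$, join $t$ to $(v,w)$ with capacity $c(e)/|Q|$.
- For each arc $e=vv'$ labelled $y$ and each $w\in Q$, join $(v,w+\chi_y)$ to $(v',w)$ with capacity $c(e)/|Q|$.
- For each $j\in J$, each state $v$, each non-empty $\sigma\subseteq Y_j$, and each $w$ with $w,\,w+\chi_{j,\sigma}\in Q^+$, join $(v,w)$ to $(v,w+\chi_{j,\sigma})$ with capacity $\beta(v)\,2^{1-|Y_j|}/|Q|$. Call this edge a *$j$-diagonal*.

*The random lift.* Let $i\notin J$ and $y\in Y_i$. Sample $P_y$ and, independently, a uniform offset $w\in Q$. We lift $P_y$ to a walk from $s_y$ to $t_y$ in $G_J$ that visits $(v,w)$ for each state $v$ of $P_y$. Each port lifts to its copy with offset $w$.

To lift an arc $vv'$, we first travel from $(v,w)$ to $(v,w+\chi_y)$. Process the indices $j\in J$ with $y\in Y_j$ in increasing order. When $j$ is processed at the vertex $(v,w')$, choose a fresh uniform subset $\tau\subseteq Y_j\setminus\{y\}$ and make the moves
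$$(v,w')\ \longrightarrow\ (v,w'+\chi_{j,\tau\cup\{y\}})\ \longrightarrow\ (v,w'+\chi_{j,\{y\}}).$$
The second move is omitted if $\tau$ is empty. The vectors $w'$ and $w$ agree on $\{j\}\times Y_j$, so both moves stay in $Q^+$ and use $j$-diagonals. After reaching $(v,w+\chi_y)$, take the copy of the arc that leads to $(v',w)$.

Send one unit of flow for each $y\in Y_i$ according to the distribution of its lifted walk. A given copy of a port or arc $e$ receives $\sum_{y\in Y_i}f_y(e)/|Q|$, which is within its capacity.

Consider the $j$-diagonal between $(v,w'')$ and $(v,w''+\chi_{j,\sigma})$. Only routes $y\in Y_j$ can use it, and there are two cases.

- If $y\in\sigma$, it can only be the first move, with $\tau=\sigma\setminus\{y\}$ and $w'=w''$.
- If $y\notin\sigma$, it can only be the second move, with $\tau=\sigma$ and $w'=w''-\chi_{j,\{y\}}$.

In either case $\tau$ and $w'$ are determined. So is $w$, because $w'-w$ depends only on $j$ and $y$. The load from $y$ is therefore at most $f_y(v)\,2^{1-|Y_j|}/|Q|$. Since $i\ne j$, the sum over $y\in Y_i\cap Y_j$ is within the capacity. Hence $G_J$ routes $d_i$.

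*The projection.* Fix $j\in J$. Define $\psi\colon V(G_J)\to\mathbb R^{Y_j}$ by
$$\psi_z(t)=\varphi_z(t),\qquad\psi_z(v,w)=\varphi_z(v)+w_{j,z}.$$
The $\ell_\infty$ distance between images is a pseudometric extending $D_j$.

A copy of a port $e$ has length at most $\rho(e)+W$. For an arc $vv'$ labelled $y$ and $z\in Y_j$, we have
$$\psi_z(v',w)-\psi_z(v,w+\chi_y)=\varphi_z(v')-\varphi_z(v)-[z=y],$$
so its copies have length at most $\rho(vv')$. This accounts for the first two sums in (1).

The $j$-diagonals have length $1$, and all other diagonals have length $0$. There are at most $|Q^+|\,2^{|Y_j|}$ $j$-diagonals at a state $v$. Their total capacity is at most $2\beta(v)|Q^+|/|Q|\le3\beta(v)$, which gives the last sum. ∎

The number $W$ does not depend on the set of states. We will absorb it by subdividing the routes finely enough.

## 4 Quality below two: proof of Theorem 1.2

In our first skeleton, a state places one token in each of $m$ copies of a fixed graph. A route moves one token across one edge.

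**Lemma 4.1.** *For every integer $L\ge3$ there is $n$ such that, for every $m\ge L^2$, some $\lfloor\exp(m/L^2)\rfloor$ perfect matchings on $2mn$ terminals are $(\frac12+\frac{15}L)$-shattered.*

*Proof.* Take $\Gamma$ from Lemma 2.5 with $\Delta=L$ and $g=2L^3$. Let each side have $n$ vertices. Direct all edges from the first side to the second, and regard the $L$ matchings as colours. Put $M=\lfloor\exp(m/L^2)\rfloor$ and choose $h_1,\dots,h_M$ from Lemma 2.4.

The terminals are $[m]\times V(\Gamma)$ and the routes are $[m]\times E(\Gamma)$. The route $(\gamma,uu')$ goes from $(\gamma,u)$ to $(\gamma,u')$. Let
$$Y_i=\{(\gamma,e): e\text{ has colour }h_i(\gamma)\}.$$
Then $|Y_i|=mn$, and $d_i$ is a perfect matching of the terminals.

Put $\Lambda=LW$. Subdivide each edge of $\Gamma$ into a directed path of $\Lambda$ edges of the same colour, obtaining $\Gamma'$. Its number of vertices, $R=2n+nL(\Lambda-1)$, satisfies
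$$nL\Lambda/2\le R\le nL\Lambda.$$

The states are the tuples $v\in V(\Gamma')^m$. An arc labelled $(\gamma,e)$ advances $v_\gamma$ by one step along the subdivided edge $e$. The terminal $(\gamma,u)$ has a port to every state with $v_\gamma=u$. The path $P_{(\gamma,e)}$ fixes the other $m-1$ coordinates uniformly at random and moves coordinate $\gamma$ along all of $e$.

For each edge $e$ of $\Gamma$, take $\pi_e\colon V(\Gamma)\to[0,1]$ from Lemma 2.6 and extend it linearly along the subdivided edges. For $z=(\gamma,e)$ and a state $v$, put $\varphi_z(v)=\Lambda\pi_e(v_\gamma)$. On terminals, put
$$\varphi_z(s_z)=-\Lambda/2,\qquad\varphi_z(t_z)=3\Lambda/2,\qquad\varphi_z(t)=\Lambda/2\ \text{ for all other }t.$$
Thus $\langle d_j,D_j\rangle\ge2\Lambda mn$. We now bound the three sums in (1).

*Arcs.* Every arc has defect at most $L^{-2}$. There are $mnL$ routes and each path has $\Lambda$ arcs, so the arcs have total capacity at most $\Lambda mnL$. They contribute at most $\Lambda mn/L$.

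*Ports.* On states, $\varphi_z$ takes values in $[0,\Lambda]$. It equals $0$ on the neighbours of $s_z$ and $\Lambda$ on the neighbours of $t_z$. Hence every port has defect at most $\Lambda/2$.

Each $d_i$ spreads one unit uniformly over the ports of each terminal, so the ports have total capacity $2mn$. They contribute at most $2mn(\Lambda/2+W)=\Lambda mn(1+2/L)$.

*Diagonals.* For $i\ne j$, let $X_{ij}(v)$ count the indices $\gamma$ such that $h_i(\gamma)=h_j(\gamma)$ and $v_\gamma$ is the tail of an edge of $\Gamma'$ of that colour. Then $\beta(v)=R^{1-m}\max_{i\ne j}X_{ij}(v)$.

For uniform $v$, the variable $X_{ij}$ is binomial, with at most $2m/L$ trials and success probability $n\Lambda/R\le2/L$. Its mean is at most $4m/L^2$, so $\mathbb E\exp(X_{ij})\le\exp(7m/L^2)$. By Jensen's inequality,
$$\mathbb E\max_{i\ne j}X_{ij}\le\ln\sum_{i\ne j}\mathbb E\exp(X_{ij})\le2\ln M+\frac{7m}{L^2}\le\frac{9m}{L^2}.$$
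Hence $3\sum_v\beta(v)\le27Rm/L^2\le27\Lambda mn/L$.

Altogether, $\mathrm{opt}(G_J,D_j)\le\Lambda mn(1+30/L)$ for $j\in J$. Observation 2.1 gives $\lambda(G_J,d_j)\le\frac12+\frac{15}L$. ∎

*Proof of Theorem 1.2.* Choose $L$ with $q(\frac12+\frac{15}L)<1$, and let $n$ be given by Lemma 4.1. For large $k$, take $m=\lfloor k/(2n)\rfloor$. Then $M=2^{\Omega(k)}$, and Lemma 2.3 applies with a constant $\delta>0$. ∎

## 5 Every constant quality: proof of Theorem 1.1

In Section 4 the ports account for half the length of each route, which limits the gap to $2$. We now send each route through many junctions, where it meets a different set of routes each time. High girth prevents these other routes from providing shortcuts.

**Lemma 5.1.** *For all integers $L\ge3$ and $m\ge1$, there are at least $\exp(m/(3L))$ demands on at most $16(mL^2)^{2L^3}$ terminals that are $(14/L)$-shattered.*

*Proof.* Let $C=[m]\times[L]$ be a set of colours. Take $\Gamma$ from Lemma 2.5 with $\Delta=mL^2$ and $g=2L^3$, and put $n=|V(\Gamma)|$. Index its perfect matchings as $\mu_{a,\alpha}$, for $a\in[L]$ and $\alpha\in C$, and view them as involutions of $V(\Gamma)$.

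*The routes.* Form a graph $B$ with layers $U_a=\{a\}\times V(\Gamma)$, for $0\le a\le L$. Join $(a-1,u)$ to $(a,\mu_{a,\alpha}(u))$ by an edge of colour $\alpha$.

Distinct edges at a vertex of $B$ come from distinct matchings. A cycle of $B$ therefore projects to a closed non-backtracking walk in $\Gamma$. Hence $B$ has girth at least $2L^3$.

The terminals are $U_0\cup U_L$, and there are $2n\le16(mL^2)^{2L^3}$ of them. The routes are the monochromatic paths from $U_0$ to $U_L$. There are $nmL$ routes, they partition $E(B)$, and each vertex lies on exactly one route of each colour.

Take $h_1,\dots,h_M$ from Lemma 2.4, with $M\ge\exp(m/(3L))$. Let $Y_i$ consist of the routes with colours $(\gamma,h_i(\gamma))$, for $\gamma\in[m]$. Each vertex of $B$ lies on exactly $m$ routes of $Y_i$, and on at most $2m/L$ routes of $Y_i\cap Y_j$ when $i\ne j$. By the girth bound, no two routes have the same pair of ends, so $d_i$ is $\{0,1\}$-valued.

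*The skeleton.* The states are the pairs $(u,x)$ with $u\in V(B)$ and $x\in\{0,\dots,W-1\}^Y$. A terminal $u$ has a port to every state $(u,x)$. For each route $y$ through $u$, we add an arc labelled $y$ from $(u,x)$ as follows.

- If $x_y<W-1$, the arc leads to $(u,x+\mathbf 1_y)$.
- If $x_y=W-1$ and $u\notin U_L$, it leads to $(u',x-(W-1)\mathbf 1_y)$, where $u'$ follows $u$ on $y$. Call this arc a *carry*.

The path $P_y$ chooses $x$ uniformly and enters $(s_y,x)$. It follows $LW$ arcs labelled $y$, exactly $L$ of which are carries. It arrives at $(t_y,x)$ and exits to $t_y$.

For each route $z$, take $\pi_z$ from Lemma 2.6 and put
$$\varphi_z(u,x)=W\pi_z(u)+x_z,\qquad\varphi_z(t)=W\pi_z(t)\quad(t\in T).$$
Then $\varphi_z(t_z)-\varphi_z(s_z)=LW$, so $\langle d_j,D_j\rangle\ge LWnm$. Again we bound the sums in (1).

*Arcs.* An arc that is not a carry has defect $0$. A carry labelled $y$ increases $\varphi_y$ by $W-(W-1)=1$. Its edge $uu'$ lies on no other route, so every other coordinate changes by at most $W/L^2$.

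The carries have total capacity at most $L|Y|=L^2nm$. Thus the arcs contribute at most $Wnm$.

*Ports.* Every port has defect at most $W$. Each $d_i$ spreads $m$ units uniformly over the ports of each terminal, so the ports have total capacity $2nm$. They contribute at most $4Wnm$.

*Diagonals.* We have $f_y(u,x)=0$ unless $u$ lies on $y$. The coordinates of $x$ other than $x_y$ are uniform and stay fixed along $P_y$, so $f_y(u,x)\le W^{1-|Y|}$. Therefore
$$\sum_{(u,x)}\beta(u,x)\le(L+1)n\,W^{|Y|}\cdot\frac{2m}L\,W^{1-|Y|}\le3Wnm.$$

By Lemma 3.2, $\mathrm{opt}(G_J,D_j)\le(1+4+9)Wnm$ for $j\in J$. Observation 2.1 gives $\lambda(G_J,d_j)\le14/L$. ∎

*Proof of Theorem 1.1.* Put $L=\lceil28q\rceil\le29q$ and $\xi=k^{1/(8L^3)}$. If $\kappa$ is small enough, the assumption on $q$ gives $\ln k\ge8L^3\ln(4L)$, that is, $\xi\ge4L$.

Take $m=3L\lceil\xi\rceil\le4L\xi$. Then $mL^2\le4L^3\xi\le\xi^4/16$, and so
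$$16(mL^2)^{2L^3}\le\xi^{8L^3}=k.$$
Lemma 5.1 thus gives $M\ge\exp(\xi)$ demands on $k$ terminals that are $\theta$-shattered with $q\theta\le1/2$.

Apply Lemma 2.3, with $\delta\ge1/4$. Sketches need at least $\exp(\xi)$ bits. If sparsifiers on $N$ vertices suffice, then $N\ge k$ is large and
$$\exp(\xi)\le N^2\log_2(4N^4+2)\le N^3.$$
Both sizes are therefore at least $\exp(\xi/3)\ge2^{\sqrt\xi}$. Finally, $\sqrt\xi=k^{1/(16L^3)}\ge k^{\kappa/q^3}$ whenever $\kappa\le1/(16\cdot29^3)$. ∎

## 6 Directed networks: proof of Theorem 1.3

In a directed network we can forbid flow from passing through other terminals. The ports then cost nothing, and girth is not needed.

*Proof of Theorem 1.3.* Put $L=\lceil25q\rceil$ and $m=\lfloor r/L\rfloor\ge r/(2L)$. Take $h_1,\dots,h_M$ from Lemma 2.4. Let $Y=[m]\times[L]$, with a separate source and sink for each route, and let $Y_i=\{(\gamma,h_i(\gamma)):\gamma\in[m]\}$. The remaining $r-mL$ pairs are isolated.

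Put $\Lambda=2W+1$. The states are the vectors $x\in\{0,\dots,\Lambda\}^Y$, with $\varphi(x)=x$. The potentials of the terminals play no role. An arc labelled $y$ increases $x_y$ by one. The terminal $s_y$ has ports to the states with $x_y=0$, and $t_y$ has ports to those with $x_y=\Lambda$. The path $P_y$ fixes the other coordinates uniformly at random and increases $x_y$ from $0$ to $\Lambda$. Hence $\sum_x\beta(x)\le2m(\Lambda+1)/L$.

Form $G_J$ as in Lemma 3.2. Direct the copies of ports out of the sources and into the sinks. Replace every other edge by two opposite edges of the same capacity. The lifted walks respect these directions, so each $d_i$ with $i\notin J$ is routable.

Let $j\in J$ and $z\in Y_j$. A directed path from $s_z$ to $t_z$ contains no other terminal. The coordinate $\psi_z$ of the projection is at most $W$ at its first internal vertex and at least $\Lambda$ at its last. Between these vertices, $\psi_z$ changes only on $j$-diagonals, and by at most one each time. The path therefore uses at least $\Lambda-W=(\Lambda+1)/2$ of them.

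The directed $j$-diagonals have total capacity at most $6\sum_x\beta(x)\le12m(\Lambda+1)/L$. Since $d_j$ consists of $m$ unit demands, $\lambda(G_J,d_j)\le24/L<1/q$.

The proof of Lemma 2.3(1) applies unchanged. Sketches therefore need $M\ge\exp(m/(3L))=2^{\Omega(r/q^2)}$ bits. ∎

## 7 Open questions

**The exponent.** Theorem 1.1 excludes size $2^{k^{o(1)}}$ at every fixed quality, while a table of all answers has size $2^{O(k^2)}$. We have not determined the best exponent of $k$.

**Question 7.1.** Do undirected networks have sketches of quality $q$ and size $2^{k^{\alpha(q)}}$, where $\alpha(q)\to0$ as $q\to\infty$?

**The threshold at two.** The proof of Theorem 1.2 stops at quality $2$ because of the cost of the ports. Does the bound $2^{\Omega(k)}$ hold at any larger quality?
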